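\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\db{\bar\partial}
\def\ii{\sqrt{-1}}
\def\vol{\mathrm{vol}}
\def\Spec{\mathrm{Spec}\,}

\newtheorem*{thma}{Theorem A}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\title[Compactification of Calabi--Yau manifolds]{Compactification of Calabi--Yau manifolds with Euclidean volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Yau's compactification conjecture for complete Ricci-flat K\"ahler manifolds with Euclidean volume growth. The holomorphic functions of polynomial growth form a finitely generated ring, and the manifold is a projective crepant resolution of the corresponding affine variety. Nothing is assumed about curvature decay, the K\"ahler class, or the tangent cones at infinity. Known examples show that the volume hypothesis is needed.
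\end{abstract}

\maketitle

\section{Introduction}

Yau conjectured in \cite{yau} that every complete Ricci-flat K\"ahler manifold is the complement of a divisor in a compact K\"ahler manifold. A statement of this kind is the first step towards classifying such metrics by algebraic geometry. Some hypothesis at infinity is unavoidable, because of the following construction.

\begin{example}\label{akl}
Apply the Gibbons--Hawking ansatz to a sequence of distinct points $x_j\in\R^3\setminus\{0\}$ with $\sum|x_j|^{-1}<\infty$. Anderson, Kronheimer, and LeBrun \cite{akl} showed that this gives complete Ricci-flat K\"ahler surfaces with infinite second Betti number. These have no compactification. Hattori \cite{hattori} showed that their volume can grow like $R^a$ for any $3<a<4$.
\end{example}

This leaves the case of Euclidean volume growth, which is the one that occurs in blow-ups of noncollapsed K\"ahler--Einstein metrics. To our knowledge, the best earlier results need one of two further assumptions.

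The first is quadratic curvature decay, which makes the tangent cones at infinity smooth away from the vertex. Under it, Liu \cite{liu} proved that the manifold is a crepant resolution of an affine variety, and the work of Conlon--Hein \cite{ch} and Sun--Zhang \cite{sz} gives a classification. The assumption is automatic for surfaces \cite{cn}, but it can fail already on $\C^3$ \cite{yli}.

The second is a polarization. Donaldson and Sun \cite{ds2} proved that blow-up limits of polarized K\"ahler--Einstein manifolds are affine, and their method applies when the K\"ahler form has a global potential. The potential serves as the weight in H\"ormander's estimate. It cannot exist if the manifold contains a compact curve.

Joyce's metrics on resolutions of non-isolated quotient singularities \cite{joyce} satisfy neither assumption. We remove both. The algebraic structure will come from the following ring.

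\begin{defi}
Let $\rho$ be the distance to a point $p$ of a complete K\"ahler manifold $M$. We write $\cO_d(M)$ for the space of holomorphic functions $h$ with $h=O((1+\rho)^d)$, and $\cO_P(M)=\bigcup_d\cO_d(M)$.
\end{defi}

\begin{thma}
Let $(M,g,\omega)$ be a connected K\"ahler manifold of complex dimension $n\geq2$ such that
\begin{equation*}
(H)\qquad\left\{\begin{aligned}
&g\mbox{ is complete and Ricci-flat},\\
&v:=\lim_{R\to\infty}\frac{\vol\, B_R(p)}{\pi^nR^{2n}/n!}>0.
\end{aligned}\right.
\end{equation*}
\begin{itemize}
\item[(i)] The ring $\cO_P(M)$ is finitely generated, and $Y=\Spec\cO_P(M)$ is a normal affine variety with canonical singularities.
\item[(ii)] $M$ is biholomorphic to a quasi-projective variety, in such a way that the natural map $M\to Y$ is a projective crepant resolution.
\item[(iii)] The number $v$ is algebraic, and $\dim\cO_d(M)=(v+o(1))\,d^n/n!$ as $d\to\infty$.
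\end{itemize}
\end{thma}

By resolution of singularities, $M$ is then the complement of a normal crossing divisor in a projective manifold. In particular it has finite topological type. Example \ref{akl} shows that, for $n=2$, no smaller exponent of volume growth would suffice.

The strategy resembles an argument of Neves and Tian \cite{nt} on Lagrangian translating solutions. The blow-downs of such a solution carry only finitely many Lagrangian angles. Neves and Tian choose a generic value outside this set and show, for static almost-calibrated solutions, that its level set cannot escape to infinity: blowing down at the scale of an escaping point would produce the forbidden angle. It follows that the ends are finite covers of planes. No rate of convergence to the blow-down is used.

Here the angles correspond to the degrees of homogeneous holomorphic functions on the blow-downs of $M$. These are algebraic numbers, so we choose a transcendental number $d$. An obstruction to solving the $\db$-equation with growth rate $d$, blown down at its own scale, would produce a holomorphic function of degree $d$. This gives an $L^2$ estimate without a plurisubharmonic weight, and from it a proper map onto an affine variety. Avoiding exceptional weights is familiar for smooth conical ends \cite{lm}. Our cones may be singular and are not known to be unique.

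Section \ref{basic} contains the notation and a lemma showing that the curvature of our weights does not concentrate on the singular set of a blow-down. Section \ref{blow} describes the holomorphic functions on blow-downs. In Section \ref{quasi} we assume that $M$ is a modification of an affine variety by functions of polynomial growth, and deduce that it is quasi-projective. In Section \ref{final} we prove the $L^2$ estimate and verify that assumption.

\subsection{Open questions}
The first question is whether $\cO_P(M)$ is finitely generated when the Ricci curvature is only nonnegative and the volume growth is Euclidean. The degrees need not be algebraic in that case, so one needs another reason for some large numbers to be omitted by all blow-downs.

The second is whether Proposition \ref{key} has a local version on balls that are close to a cone. This would be a step towards a complex structure on noncollapsed limits of unpolarized K\"ahler--Einstein manifolds. Our proof uses all large scales.

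\section{Notation and basic estimates}\label{basic}

From now on $M$ satisfies (H). The letters $A$ and $c$ denote positive constants that may change from line to line. We use freely the Sobolev inequality $\|w\|_{L^{2n/(n-1)}}\leq A\|\nabla w\|_{L^2}$, the mean value inequality, and the Cheng--Yau gradient estimate. Since $\pi_1(M)$ is finite \cite{and1} and $K_M$ is flat, some power $K_M^\ell$ has a parallel section $\Omega$ of unit length.

We recall the structure of $M$ at infinity.

\smallskip
\noindent{\bf (B1)} \cite{and2,cc,cn}. Every sequence $R_i\to\infty$ has a subsequence for which $M_i:=(M,R_i^{-2}g,p)$ converges, in the pointed measured Gromov--Hausdorff sense, to a metric cone $(C,o)$. We call $C$ a {\em blow-down}. There is a closed dilation-invariant set $S\ni o$, of Hausdorff dimension at most $2n-4$, such that $C^\circ:=C\setminus S$ is a connected Ricci-flat K\"ahler manifold. The metrics, the complex structures, and the normalized sections $\Omega$ converge smoothly through embeddings of compact subsets of $C^\circ$ into $M_i$. We use these embeddings to transplant functions and forms. Tangent cones of $C$ have the same properties.

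\smallskip
\noindent{\bf (B2)} \cite{cc,ding,huang,jiang}. The Sobolev, mean value, and gradient estimates hold on $C$. A harmonic function on $B_s(o)$ is a locally uniformly convergent sum of homogeneous harmonic functions. Terms of different degrees are orthogonal on the link, and the degrees form a discrete subset of $[0,\infty)$ with finite multiplicities.

\smallskip
By its dimension, $S$ has zero capacity: there are cutoff functions that vanish near $S$ and tend to $1$ in $W^{1,2}$ on bounded sets. Hence a harmonic function on $C^\circ$ is harmonic on $C$ if, on bounded sets, it is bounded or in $W^{1,2}$. In the same way, locally bounded subsolutions extend across $S$.

A function on an open subset of $C$ is called {\em holomorphic} if it is continuous, and holomorphic off $S$. It is then harmonic and locally Lipschitz. The homogeneous terms of a holomorphic function $h$ on $B_s(o)$ are holomorphic. Indeed, the lowest one is $\lim_{t\to0}t^{-\lambda}h(t\,\cdot)$, and we can subtract it and continue.

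Let $r$ be the distance to $o$ and $\psi=r^2/2$. On $C^\circ$ we have $\nabla^2\psi=g$, so
\begin{equation}\label{cone}
\psi_{a\bar b}=g_{a\bar b},\qquad \nabla_{\bar a}\nabla_{\bar b}\psi=0,\qquad|\partial\psi|^2=\psi,\qquad\int_Ce^{-\psi}=(2\pi)^nv.
\end{equation}
The Green function $G$ of $M$ with pole $p$ is asymptotic to a positive multiple of $\rho^{2-2n}$ \cite{cm}. Fix a smooth function $\Psi>0$ that equals a multiple of $G^{-1/(n-1)}$ outside a compact set, with $2\Psi/\rho^2\to1$. There $\Delta\Psi=n|\nabla\Psi|^2/\Psi$. By the gradient estimate, the functions $\psi_i:=R_i^{-2}\Psi$ satisfy
\begin{equation}\label{psi}
|\nabla\psi_i|^2\leq A\psi_i,\qquad|\Delta\psi_i|\leq A\qquad\mbox{on }M_i.
\end{equation}
They converge to $\psi$ uniformly on bounded sets. The convergence is smooth on compact subsets of $C^\circ$, because $\psi_i^{1-n}$ is harmonic there.

For a weight $\phi$, let $\|\cdot\|_\phi$ be the norm of $L^2(e^{-\phi})$ and $\db^*_\phi$ the adjoint of $\db$. For a $(0,1)$-form $\alpha$ we have $\db_\phi^*\alpha=-g^{a\bar b}(\nabla_a\alpha_{\bar b}-\phi_a\alpha_{\bar b})$, and we set
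$$Q_\phi(\alpha)=\|\db\alpha\|^2_\phi+\|\db^*_\phi\alpha\|_\phi^2,\qquad\cL_\phi(\alpha)=\phi_{a\bar b}\,\alpha^a\overline{\alpha^b},\qquad\alpha^a=g^{a\bar b}\alpha_{\bar b}.$$
Write $\bar\nabla$ for the $(0,1)$ part of $\nabla$. Since the Ricci curvature vanishes, the Bochner--Kodaira formula gives, for $\alpha$ with compact support,
\begin{equation}\label{bk}
Q_\phi(\alpha)=\int\left(|\bar\nabla\alpha|^2+\cL_\phi(\alpha)\right)e^{-\phi},\qquad 2Q_0(\alpha)=\int|\nabla\alpha|^2.
\end{equation}

We have no pointwise lower bound for the complex Hessian of $\psi_i$ near $S$. The next lemma says that none is needed.

\begin{lemm}\label{compact}
Let $M_i\to C$, let $I$ be a compact interval, and let $\Phi_i\to\Phi$ in $C^2(I)$. Put $\phi_i=\Phi_i(\psi_i)$ and $\phi=\Phi(\psi)$. Suppose that $\alpha_i$ are smooth $(0,1)$-forms on $M_i$, supported in $\{\psi_i\in I\}$, with $\|\alpha_i\|_{\phi_i}^2+Q_{\phi_i}(\alpha_i)$ bounded.

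Then a subsequence converges weakly in $W^{1,2}_{loc}(C^\circ)$ to some $\alpha\in W^{1,2}(C^\circ)$, and
$$\|\alpha\|_\phi=\lim_i\|\alpha_i\|_{\phi_i},\qquad\int_{C^\circ}\left(|\bar\nabla\alpha|^2+\cL_\phi(\alpha)\right)e^{-\phi}\leq\liminf_iQ_{\phi_i}(\alpha_i).$$
\end{lemm}

\begin{proof}
On the support of $\alpha_i$ both $\phi_i$ and $\nabla\phi_i$ are uniformly bounded. So $Q_0(\alpha_i)$ is bounded, and by \eqref{bk} so is $\int|\nabla\alpha_i|^2$. This gives the weak limit, and shows that $w=|\alpha_i|$ is bounded in $W^{1,2}(M_i)$.

Multiply Bochner's formula for $\psi_i$ by $w^2$ and integrate by parts:
$$\int w^2|\nabla^2\psi_i|^2=\int\Big(w^2(\Delta\psi_i)^2+2w\Delta\psi_i\langle\nabla w,\nabla\psi_i\rangle-2w\nabla^2\psi_i(\nabla w,\nabla\psi_i)\Big).$$
By \eqref{psi} and the Cauchy--Schwarz inequality, $\int w^2|\nabla^2\psi_i|^2\leq A$. For any measurable $E\subset M_i$, the H\"older and Sobolev inequalities now give
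\begin{align*}
\int_E\left(|\alpha_i|^2+|\cL_{\phi_i}(\alpha_i)|\right)&\leq A\int_E(1+|\nabla^2\psi_i|)w^2\\
&\leq A\Big(\int_Ew^2\Big)^{1/2}\leq A\,\vol(E)^{1/(2n)}.
\end{align*}
Take for $E$ the part of $\{\psi_i\in I\}$ outside the image of a compact domain $K\subset C^\circ$. By volume convergence, $\limsup_i\vol(E)$ is as small as we wish when $K$ is large. On $K$, the forms converge strongly in $L^2$ and the weights converge in $C^2$. Both claims follow from \eqref{bk} and the weak lower semicontinuity of the gradient term.
\end{proof}

\section{Blow-down Theorem}\label{blow}

Fix a blow-down $M_i\to C$. Let $\cR_\lambda$ be the space of holomorphic functions on $C$ that are homogeneous of degree $\lambda$, and let $\cR=\bigoplus_\lambda\cR_\lambda$. We list the degrees with multiplicity as $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$.

\begin{thm}\label{scale}
The following hold.
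\begin{itemize}
\item[(i)] The ring $\cR$ is finitely generated. A finite set of generators defines a proper injective map $C\to\C^N$ that is an immersion on $C^\circ$.
\item[(ii)] $\lim_{t\to0^+}t^n\sum_je^{-t\lambda_j}=v$.
\item[(iii)] The numbers $v$ and $\lambda_j$ are algebraic.
\end{itemize}
\end{thm}

\begin{rmk}
For cones arising from polarized manifolds this is due to Donaldson and Sun \cite{ds2}, and (iii) rests on the volume minimization principle of Martelli, Sparks, and Yau \cite{msy}. Hallgren and Zhang \cite{hz} have obtained closely related algebraicity results for singular K\"ahler--Ricci shrinkers. We claim no novelty for the statement, and prove it because we need it for blow-downs of an unpolarized manifold.
\end{rmk}

We start with H\"ormander's estimate on the cone.

\begin{lemm}\label{horm}
For every $k>0$ and $u\in C_c^\infty(C^\circ)$ there is a holomorphic function $h$ on $C$ with $\|u-h\|^2_{k\psi}\leq\frac2k\|\db u\|^2_{k\psi}$.
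\end{lemm}

\begin{proof}
On $M_i$, all norms and adjoints refer to the weight $k\psi_i$. Fix $D$. For large $i$,
\begin{equation}\label{coer}
Q(\alpha)\geq\tfrac k2\|\alpha\|^2\quad\mbox{for all $\alpha$ supported in }B_D(p)\subset M_i.
\end{equation}
Otherwise we could apply Lemma \ref{compact} to counterexamples of norm one, and $\cL_{k\psi}(\alpha)=k|\alpha|^2$ would give $k\leq k/2$. So \eqref{coer} holds with $D=D_i$ for some $D_i\to\infty$.

Transplant $u$ to a function $u_i$ on $M_i$. By the Lax--Milgram theorem there is a $(0,1)$-form $\beta_i\in W_0^{1,2}(B_{D_i}(p))$, smooth in the interior, with
$$(\db\db^*+\db^*\db)\beta_i=\db u_i,\qquad Q(\beta_i)\leq\tfrac2k\|\db u_i\|^2.$$
Put $h_i=u_i-\db^*\beta_i$, so that $\db h_i=\db^*\db\beta_i$. Let $\chi$ be supported in $B_{D_i}(p)$ and equal to $1$ on $B_{D_i/2}(p)$, with $|\nabla\chi|\leq4/D_i$. Then
$$\|\chi\db h_i\|^2=\langle2\chi\,\db\chi\wedge\db h_i,\db\beta_i\rangle\leq AD_i^{-1}\|\chi\db h_i\|,$$
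and so $\db h_i\to0$ in $L^2$ on bounded sets. Since $\int|\nabla f|^2=2\int|\db f|^2$ for compactly supported $f$, the $h_i$ are bounded in $W^{1,2}$ on bounded sets. A weak limit $h$ is holomorphic on $C^\circ$ and lies in $W^{1,2}$ on bounded sets, so it is holomorphic on $C$. The estimate follows from $\|u_i-h_i\|^2\leq Q(\beta_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scale}]
Choose $e_j\in\cR_{\lambda_j}$ orthonormal for $\|\cdot\|_\psi$. By (B2) and scaling, the functions $k^{(n+\lambda_j)/2}e_j$ form an orthonormal basis of the holomorphic functions in $L^2(e^{-k\psi})$. The Bergman function of this space is therefore
$$\cB_k=P_ke^{-k\psi},\qquad P_k=\sum_jk^{n+\lambda_j}|e_j|^2.$$
Proposition \ref{peak} says that $\cB_k\leq Ak^n$, and that $(2\pi/k)^n\cB_k\to1$ locally uniformly on $C^\circ$. By dominated convergence and \eqref{cone},
$$k^{-n}\sum_j(1+1/k)^{-n-\lambda_j}=k^{-n}\int_C\cB_ke^{-\psi}\longrightarrow v.$$
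This proves (ii), and shows that $\#\{j:\lambda_j\leq d\}\leq Ad^n$ for $d\geq1$.

By Proposition \ref{peak} and (B2), the ring $\cR$ separates the points of $C$ and gives local coordinates on $C^\circ$. In particular it separates each point of the link from $o$. The link is compact, so finitely many homogeneous functions of positive degree have no common zero on it, and they define a proper map. Lemma \ref{algebra} now gives (i), and shows that $\cR$ has transcendence degree $n$.

We turn to (iii). Let $d_1,\ldots,d_N>0$ be the degrees of homogeneous generators, and let $\Gamma\subset\R$ be the $\Q$-span of $1,d_1,\ldots,d_N$. Consider
$$\mathcal P=\{\eta\in\mathrm{Hom}_\Q(\Gamma,\R):\ \eta(1)=1,\ \eta(d_a)>0\mbox{ for all }a\}.$$
It contains the inclusion $\xi:\Gamma\to\R$. For $\eta\in\mathcal P$ there is $c>0$ with $c\lambda_j\leq\eta(\lambda_j)\leq\lambda_j/c$ for all $j$. By the Hilbert--Serre theorem,
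$$\sum_je^{-t\eta(\lambda_j)}=\frac{\sum_\gamma c_\gamma e^{-t\eta(\gamma)}}{\prod_a(1-e^{-t\eta(d_a)})},$$
where the numerator is a finite sum over $\gamma\in\Gamma$, with integers $c_\gamma$ independent of $\eta$. By (ii), the pole at $t=0$ has order $n$. Hence
$$V(\eta):=\lim_{t\to0^+}t^n\sum_je^{-t\eta(\lambda_j)}$$
is a rational function with rational coefficients, in the coordinates given by a basis of $\Gamma$. Also $V(\xi)=v$.

We claim that $V(\eta)>v$ for all $\eta\neq\xi$ in $\mathcal P$. Granting this, $\xi$ is the unique minimum point of a semialgebraic function defined over $\Q$. By the Tarski--Seidenberg theorem its coordinates are algebraic, and (iii) follows.

Fix $\eta\in\mathcal P$. Multiplication by $\eta(\lambda)$ on $\cR_\lambda$ defines a derivation of $\cR$. Near a point of $C^\circ$, choose homogeneous $f_1,\ldots,f_n\in\cR$ that are local coordinates, and set
$$Z_\eta=\sum_a\eta(\deg f_a)\,f_a\,\frac\partial{\partial f_a}.$$
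Every element of $\cR$ is algebraic over $\C(f_1,\ldots,f_n)$, so $Z_\eta$ induces the given derivation on all of $\cR$. Therefore $Z_\eta$ is a globally defined, dilation-invariant, holomorphic vector field on $C^\circ$.

Write $(df_1\wedge\cdots\wedge df_n)^{\ell}=J\Omega$. The function $J\not\equiv0$ is holomorphic on $C^\circ$, bounded on bounded sets, and homogeneous of degree $\ell(\sum\deg f_a-n)$. So it belongs to $\cR$. Since $\Omega$ is parallel, its Lie derivative along $Z_\eta$ is $\ell(\nabla_aZ_\eta^a)\Omega$. Differentiating the identity along $Z_\eta$, we get $\nabla_aZ^a_\eta=\eta(n)=n$.

Let $H=Z_\eta\psi$. It is homogeneous of degree two, and \eqref{cone} gives
\begin{equation}\label{ham}
H_{\bar b}=g_{a\bar b}Z_\eta^a,\qquad\Delta H=2n=\Delta\psi.
\end{equation}
The functions $p_j=k^{n+\lambda_j}|e_j|^2/P_k$ are nonnegative and add up to one. Put
$$H_k:=\frac1kZ_\eta\log P_k=\frac1k\sum_j\eta(\lambda_j)\,p_j.$$
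Since $k^{-1}\log P_k\to\psi$ locally uniformly on $C^\circ$, we have $H_k\to H$ as distributions. For $\eta=\xi$ the limit is $\psi$. Comparing the two sums, we see that $H$ is real and $c\psi\leq H\leq\psi/c$. So $H-\psi$ is harmonic on $C$ and homogeneous of degree two. It is thus orthogonal to the constants on the link, and
\begin{equation}\label{mean}
\int_C(H-\psi)e^{-\psi}=0.
\end{equation}

Since $\int_C\cB_kp_j=1$, Jensen's inequality gives
$$\sum_je^{-\eta(\lambda_j)/k}=\int_C\cB_k\sum_jp_je^{-\eta(\lambda_j)/k}\geq\int_C\cB_ke^{-H_k}.$$
Let $\chi\in C_c^\infty(C^\circ)$ with $0\leq\chi\leq1$. Dividing by $k^n$ and using $e^{-H_k}\geq e^{-H}(1+H-H_k)$, we find
$$(2\pi)^nV(\eta)\geq\liminf_{k\to\infty}\int\chi e^{-H_k}\geq\int\chi e^{-H}.$$
Let $\chi$ increase to $1$. By \eqref{mean},
$$(2\pi)^nV(\eta)\geq\int_Ce^{-H}\geq\int_Ce^{-\psi}(1+\psi-H)=(2\pi)^nv.$$
If $V(\eta)=v$, then $H=\psi$. By \eqref{ham} this means $Z_\eta=Z_\xi$, and so $\eta=\xi$.
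\end{proof}

\section{Affine reduction implies quasi-projectivity}\label{quasi}

\begin{defi}
An {\em affine reduction} of $M$ is a proper bimeromorphic holomorphic map $\pi:M\to Y$ onto a normal affine variety, under which regular functions pull back to elements of $\cO_P(M)$.
\end{defi}

An analytic modification of an affine variety need not be algebraic, so the next statement requires an argument.

\begin{thm}\label{main}
If $\pi:M\to Y$ is an affine reduction, then $Y$ has canonical singularities, and $M$ is biholomorphic over $Y$ to a projective crepant resolution of $Y$.
\end{thm}

\begin{proof}
The map $\pi$ is an isomorphism over the complement of an analytic set of codimension at least two. So $\Omega$ trivializes the analytic reflexive sheaf $K_Y^{[\ell]}$. It follows that $\ell K_Y$ is Cartier, that $\pi$ is crepant, and that $Y$ has canonical singularities.

By \cite[Corollary 1.4.3]{bchm} there is a projective crepant birational morphism $Y'\to Y$ with $Y'$ terminal and $\Q$-factorial. Let $\tilde Y\to Y'$ be a projective resolution. Write $\tilde Y=\bar Y\setminus D_\infty$, with $\bar Y$ smooth and projective and $D_\infty$ a simple normal crossing divisor.

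\begin{lemm}\label{hodge}
The group $H^2(\tilde Y,\R)$ is spanned by classes of algebraic divisors.
\end{lemm}

\begin{proof}
We first show that every $\sigma\in H^0(\bar Y,\Omega_{\bar Y}^2(\log D_\infty))$ vanishes, by a version of Nevanlinna's lemma on the logarithmic derivative. Both $M$ and $\tilde Y$ are smooth proper modifications of $Y$, so $\sigma$ defines a holomorphic $2$-form on $M$. By the Bochner formula, $|\sigma|$ is subharmonic.

Near each point of $\bar Y$, the logarithmic cotangent bundle has a frame $dz_a/z_a$ with $z_a$ rational functions. Each $z_a$ is a quotient of regular functions on $Y$. As $\bar Y$ is compact, there are finitely many nonzero $h_a\in\cO_P(M)$ such that, almost everywhere on $M$,
\begin{equation}\label{logform}
|\sigma|\leq A\sum_a\big|\nabla\log|h_a|\big|^2.
\end{equation}

Let $h$ be one of them, write $B_R=B_R(p)$, and put $w=1+\sup_{B_{4R}}\log|h|-\log|h|$. This function is superharmonic and at least $1$ on $B_{4R}$. For large $R$, the weak Harnack inequality and the logarithmic Caccioppoli inequality give
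$$R^{-2n}\int_{B_R}w\leq A\inf_{B_R}w\leq A\log R,\qquad R^{-2n}\int_{B_R}\frac{|\nabla w|^2}{w^2}\leq\frac A{R^2}.$$
By H\"older's inequality, $R^{-2n}\int_{B_R}|\nabla w|^{2/3}\leq A(\log R/R)^{2/3}$. Hence \eqref{logform} implies that $R^{-2n}\int_{B_R}|\sigma|^{1/3}\to0$. The mean value inequality for nonnegative subharmonic functions holds with every positive exponent \cite{ls}, so $\sigma=0$.

In the mixed Hodge structure on $H^2(\tilde Y)$, only types $(a,b)$ with $a,b\leq2\leq a+b$ occur. Moreover $F^2$ is the space of logarithmic $2$-forms, and the weight two part is the image of $H^2(\bar Y)$ \cite[\S3.2]{deligne}. We have shown that $F^2=0$. By Hodge symmetry only the type $(1,1)$ remains, so $H^2(\bar Y)\to H^2(\tilde Y)$ is onto. Also $H^{2,0}(\bar Y)=0$, and the Lefschetz theorem on $(1,1)$-classes finishes the proof.
\end{proof}

Choose a complex manifold $W$ with proper modifications $\mu:W\to M$ and $\tilde\mu:W\to\tilde Y$ over $Y$. Both $M$ and $Y'$ are terminal and crepant over $Y$. So a prime divisor of $W$ is exceptional over $M$ if and only if $\Omega$ vanishes along it, and the same holds for $Y'$. Thus $M$ and $Y'$ are isomorphic in codimension one.

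By Lemma \ref{hodge}, the closed current $\tilde\mu_*\mu^*\omega$ is cohomologous to an algebraic $\R$-divisor on $\tilde Y$. Let $D'$ be its push-forward to $Y'$, and let $D$ be the strict transform of $D'$ on $M$. Outside an analytic subset of $M$ of codimension at least two, $\mu$ and $\tilde\mu$ identify $M$ with an open subset of $\tilde Y$, on which $D$ is cohomologous to $\omega$. Removing such a subset does not change $H^2$. Therefore
\begin{equation}\label{class}
c_1(D)=[\omega]\quad\mbox{in }H^2(M,\R).
\end{equation}
After adding the divisor of a regular function on $Y$, we may assume $D'\geq0$.

For small $\varepsilon>0$ the pair $(Y',\varepsilon D')$ is klt, and $K_{Y'}+\varepsilon D'$ is big over $Y$ because $Y'\to Y$ is birational. By \cite[Theorem 1.2]{bchm} the pair has a log canonical model over $Y$. Since $K_{Y'}$ is pulled back from $Y$, this is a normal variety $X$, projective over $Y$, with the following properties:
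\begin{itemize}
\item the birational map $Y'\dashrightarrow X$ extracts no divisors;
\item the push-forward $D_X$ of $D'$ is $\R$-Cartier and ample over $Y$;
\item on a common resolution, the pull-back of $D'$ is at least that of $D_X$.
\end{itemize}

Modify $W$ so that it also has a holomorphic map $\nu:W\to X$ over $Y$, and put $E=\mu^*D-\nu^*D_X$. The first property gives $\nu_*E=0$, and the third gives $\mu_*E\geq0$. By \eqref{class}, $E$ is nonnegative on curves contracted by $\nu$. By the second property, $-E$ is nonnegative on curves contracted by $\mu$.

The negativity lemma \cite[Lemma 1.3]{wang} says that if $f$ is a proper modification of normal complex varieties, $B$ is $\R$-Cartier, $-B$ is $f$-nef, and $f_*B\geq0$, then $B\geq0$. Applied to $(\mu,E)$ and to $(\nu,-E)$, it gives $E=0$.

So $\int_\Sigma\mu^*\omega=\nu^*D_X\cdot\Sigma$ for every compact curve $\Sigma\subset W$. Any such curve lies over a point of $Y$, and hence $\mu$ and $\nu$ contract the same curves. The fibres of both maps are connected and Moishezon, so they are connected by chains of curves. It follows that $\mu$ and $\nu$ have the same fibres. Since $M$ and $X$ are normal, they are biholomorphic over $Y$.
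\end{proof}

\section{Proof of main theorem}\label{final}

It remains to construct an affine reduction and to count functions. The main step is the following estimate, which plays the role of the compactness of generic level sets in \cite[Section 5]{nt}.

\begin{prop}\label{key}
Let $d>0$ be transcendental. On $(M,R^{-2}g)$ put
$$\tau=\log(1+R^{-2}\Psi),\qquad\phi=(n+d)\tau.$$
There are $c>0$ and $R_0$ such that, for all $R\geq R_0$ and all smooth compactly supported $(0,1)$-forms $\alpha$,
$$Q_\phi(\alpha)\geq c\,\|\alpha\|^2_{\phi+\tau}.$$
\end{prop}

\begin{proof}
If not, there are $R_i'\to\infty$, positive numbers $\varepsilon_i\to0$, and forms $\alpha_i\neq0$ with $Q_\phi(\alpha_i)\leq\varepsilon_i\|\alpha_i\|_{\phi+\tau}^2$ for $R=R_i'$.

We first find a scale at which $\alpha_i$ lives. For $l\in\Z$, let $m_l$ and $q_l$ be the contributions of the shell $\{l\leq\tau<l+1\}$ to $\|\alpha_i\|^2_{\phi+\tau}$ and to $\|\db\alpha_i\|_\phi^2+\|\db_\phi^*\alpha_i\|^2_\phi$. There is an integer $j=j_i$ with
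\begin{equation}\label{select}
\sum_{l\in\Z}\frac{m_{j+l}+\varepsilon_i^{-1}q_{j+l}}{1+l^2}<8m_j.
\end{equation}
Indeed, since $\sum_l(1+l^2)^{-1}<4$, the inequality holds after summing both sides over $j\in\Z$. Necessarily $m_j>0$, and so $j\geq0$.

We now blow down at this scale. Put $R_i=e^{j_i/2}R_i'$ and $\kappa_i=e^{-j_i}$. Along a subsequence, $M_i=(M,R_i^{-2}g,p)\to C$ and $\kappa_i\to\kappa\in[0,1]$. On $M_i$ we use
$$\tau_i=\tau-j_i=\log(\kappa_i+\psi_i),\qquad\phi_i=(n+d)\tau_i.$$
This change multiplies all the $m_l$ and $q_l$ by the same factor. Normalize $\alpha_i$ so that $m_{j_i}=1$. By \eqref{select}, we may assume that for every $l$
$$q_{j_i+l}\to0,\qquad m_{j_i+l}\to\bar m_l,\qquad\mbox{where}\quad\sum_l\frac{\bar m_l}{1+l^2}\leq8.$$

Fix $\chi\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$. For a positive integer $L$, let $\chi_L=\chi(\tau_i/L)$. By \eqref{psi} we have $|\nabla\tau_i|^2\leq Ae^{-\tau_i}$, and so
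\begin{equation}\label{tail}
\limsup_{i\to\infty}Q_{\phi_i}(\chi_L\alpha_i)\leq\frac A{L^2}\sum_{L\leq|l|\leq2L}\bar m_l\leq A\sum_{|l|\geq L}\frac{\bar m_l}{1+l^2}.
\end{equation}
The right side tends to zero as $L\to\infty$.

Apply Lemma \ref{compact} to $\chi_L\alpha_i$ for each $L$, and take a diagonal subsequence. The $\alpha_i$ converge to a form $\alpha$ on $C^\circ$ that lies in $W^{1,2}$ on every annulus. It is not zero, because $m_{j_i}=1$ and no mass is lost in the limit. Since $q_{j_i+l}\to0$, it satisfies $\db^*_{\phi_\infty}\alpha=0$, where $\phi_\infty=(n+d)\log(\kappa+\psi)$. By \eqref{cone},
\begin{equation}\label{levi}
\cL_{\phi_\infty}(\alpha)=\frac{n+d}{(\kappa+\psi)^2}\Big(\kappa|\alpha|^2+|\db\psi|^2|\alpha|^2-|\langle\alpha,\db\psi\rangle|^2\Big)\geq0.
\end{equation}
Therefore Lemma \ref{compact} and \eqref{tail} force $\bar\nabla\alpha=0$ and $\cL_{\phi_\infty}(\alpha)=0$ on $C^\circ$.

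If $\kappa>0$, then \eqref{levi} gives $\alpha=0$, a contradiction. If $\kappa=0$, it gives $\alpha=f\,\db\psi$ for some function $f\not\equiv0$. Since $\bar\nabla\db\psi=0$, the function $f$ is holomorphic on $C^\circ$. Using \eqref{cone} again,
$$0=-\db^*_{\phi_\infty}(f\,\db\psi)=r\partial_rf+nf-(n+d)f.$$
So $f$ is homogeneous of degree $d$. It lies in $W^{1,2}$ on annuli, and by homogeneity on bounded sets. Hence it is holomorphic on $C$. This contradicts Theorem \ref{scale} (iii), because $d$ is transcendental.
\end{proof}

The estimate lets us lift functions from any blow-down.

\begin{lemm}\label{lift}
Let $M_i\to C$, $f\in\cR_\lambda$, and $d>\lambda$. There are $h_i\in\cO_d(M)$ which, viewed on $M_i$, converge to $f$ uniformly on bounded sets.
\end{lemm}

\begin{proof}
After decreasing $d$, we may assume that it is transcendental. Take $\tau$ and $\phi$ as in Proposition \ref{key}, with $R=R_i$. Since $M$ is complete, the estimate extends to all forms in the domains of $\db$ and $\db_\phi^*$. H\"ormander's duality argument \cite[Chapter VIII]{demailly} then gives, for each $u\in C^\infty_c(M_i)$, a holomorphic function $h$ on $M$ with
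\begin{equation}\label{solve}
\|u-h\|_\phi^2\leq c^{-1}\|\db u\|^2_{\phi-\tau}.
\end{equation}
As $\|h\|_\phi<\infty$, the mean value inequality shows that $h\in\cO_d(M)$.

Given $\varepsilon>0$, there is $\chi\in C^\infty_c(C^\circ)$ with
$$\int_C\big((1-\chi)^2+(1+\psi)|\nabla\chi|^2\big)|f|^2(1+\psi)^{-n-d}<\varepsilon.$$
Indeed, cutting off at a large radius $D$ costs $O(D^{2\lambda-2d})$, and $S$ has zero capacity. Transplant $\chi f$ to $M_i$, apply \eqref{solve}, and let $\varepsilon$ tend to zero slowly with $i$. The resulting $h_i$ converge to $f$ in $L^2$ on bounded sets. By the gradient estimate they converge uniformly there.
\end{proof}

The upper bound in the next lemma is the three-circle argument of \cite{ds2}.

\begin{lemm}\label{count}
For every blow-down $C$ and every $d>0$,
$$\#\{j:\lambda_j<d\}\leq\dim\cO_d(M)\leq\#\{j:\lambda_j\leq d\}.$$
In particular, the degrees and their multiplicities are the same for all blow-downs.
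\end{lemm}

\begin{proof}
The lower bound follows from Lemma \ref{lift}. For the upper bound, fix a transcendental $s>d$, and write $I(R)=R^{-2n}\int_{B_R(p)}|h|^2$. We claim that there is $R_0$ such that, for all $R\geq R_0$ and all holomorphic $h$ on $M$,
$$I(2R)>4^sI(R)\quad\implies\quad I(4R)>4^sI(2R).$$
Otherwise, normalized counterexamples converge to a holomorphic function on the ball $B_4(o)$ of some blow-down, with $I(2)=1$, $I(1)\leq4^{-s}$, and $I(4)\leq4^s$. By (B2), the limit has $I(R)=\sum a_\lambda(R/2)^{2\lambda}$, with $a_\lambda\geq0$ and $\sum a_\lambda=1$. Then $\sum a_\lambda(4^{\lambda-s}+4^{s-\lambda})\leq2$. This is impossible, since $s$ is not a degree.

Iterating the claim shows that every $h\in\cO_d(M)$ satisfies $I(2R)\leq4^sI(R)$ for all $R\geq R_0$. Now take a subspace of $\cO_d(M)$ of finite dimension $m$, and choose bases that are orthonormal on the unit balls of $M_i\to C$. A subsequence converges to a basis of an $m$-dimensional space of holomorphic functions on $B_2(o)$, all of whose elements satisfy $I(2)\leq4^sI(1)$. Each nonzero element therefore has a nonzero term of degree at most $s$. So $m\leq\#\{j:\lambda_j\leq s\}$, and we let $s$ decrease to $d$.
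\end{proof}

\begin{lemm}\label{proper}
There are $d_0,R_0,c>0$ such that, whenever $\rho(x)\geq R_0$, some $h\in\cO_{d_0}(M)$ satisfies
$$|h(x)|\geq c,\qquad|h(z)|\leq\frac{\rho(z)}{\rho(x)}\quad\mbox{if }\rho(z)\leq\rho(x).$$
\end{lemm}

\begin{proof}
By the gradient estimate, it is enough to find $h$ with $|h(x)|\geq c$, $h(p)=0$, and $|h|\leq1$ on $B_{\rho(x)}(p)$. Suppose that this fails at a point $x_i$ for $(d_0,R_0,c)=(i,i,1/i)$. Blow down with $R_i=\rho(x_i)$, so that $x_i$ converges to a point $x$ in the link of $C$. By Theorem \ref{scale} (i), there is a homogeneous $f\in\cR$ of positive degree with $f(x)\neq0$ and $|f|\leq1/2$ on $B_1(o)$. If $h_i$ are the lifts of $f$ given by Lemma \ref{lift}, then $h_i-h_i(p)$ has the required properties for large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Part (iii) follows from Theorem \ref{scale}, Lemma \ref{count}, and Karamata's Tauberian theorem.

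Let $F:M\to\C^N$ be given by a basis of $\cO_{d_0}(M)$. On this finite-dimensional space $\sup_{B_1(p)}|h|$ is a norm, so the function in Lemma \ref{proper} has coefficients of size $O(1/\rho(x))$. Hence $|F(x)|\geq c\rho(x)$ outside a compact set, and $F$ is proper.

Fix a blow-down $M_i\to C$, and let $f$ be the map defined by homogeneous generators of $\cR$. By Lemma \ref{lift}, it is the limit of maps $h^i$ with components in $\cO_P(M)$. The convergence is smooth on compact subsets of $C^\circ$. Let $K\subset C^\circ$ be a small closed ball, and let $K_i\subset M_i$ be its image. For large $i$, the map $h^i$ is an immersion on $K_i$.

We can now apply Lemma \ref{algebra}. The ring $\cO_P(M)$ is finitely generated, and $\pi:M\to Y=\Spec\cO_P(M)$ is a proper surjection onto a variety of dimension $n$. A meromorphic function that is integral over $\cO_P(M)$ is bounded by a power of $2+\rho$, so it belongs to $\cO_P(M)$. Thus $Y$ is normal.

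We claim that, for large $i$, each point of $K_i$ is alone in its fibre. If not, along a subsequence there are $x_i\in K_i$ and $y_i\neq x_i$ with $\pi(x_i)=\pi(y_i)$. Lemma \ref{proper}, applied at $y_i$, shows that $\rho(y_i)\leq A\rho(x_i)\leq AR_i$. So we may assume that $x_i\to x\in K$ and $y_i\to y\in C$. Then $f(x)=f(y)$, and $x=y$ because $f$ is injective. But $h^i$ converges smoothly to an immersion near $x$, so for large $i$ it is injective on a fixed neighborhood of $x$. This contradicts $h^i(x_i)=h^i(y_i)$.

Since $\pi(K_i)$ has interior points, $\pi$ has degree one. It is therefore an affine reduction, and Theorem \ref{main} completes the proof of (i) and (ii).
\end{proof}

\appendix

\section{ }

The following is a form of the Poincar\'e--Siegel counting argument, as used by Mok \cite{mok}. Let $X$ be either $M$ or a blow-down. In the first case we set $S=\emptyset$ and $X^\circ=M$.

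\begin{lemm}\label{algebra}
Let $\cA=\bigcup_d\cA_d$ be a filtered algebra of holomorphic functions on $X$, with $\dim\cA_d\leq Ad^n$ for $d\geq1$. Suppose that finitely many elements of $\cA$ define a proper map $F:X\to\C^N$ that is an immersion at some point of $X^\circ$. Then $\cA$ is a finitely generated domain of dimension $n$, and $X\to\Spec\cA$ is proper and surjective.
\end{lemm}

\begin{proof}
The ring $\cA$ is a domain because $X^\circ$ is connected. Choose components $f_1,\ldots,f_n$ of $F$ with independent differentials at some point. They are algebraically independent, and lie in some $\cA_{d_0}$. If $h_1,\ldots,h_l\in\cA_{d_1}$ are linearly independent over $\C(f_1,\ldots,f_n)$, then multiplying them by monomials of degree at most $m$ gives
$$l\binom{m+n}n\leq A(md_0+d_1)^n.$$
Letting $m\to\infty$, we get $l\leq An!\,d_0^n$. So the fraction field of $\cA$ is a finite extension of $\C(f_1,\ldots,f_n)$.

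The Zariski closure $V$ of $F(X)$ is thus irreducible of dimension $n$. We show that $F(X)=V$. Since $F$ is proper and locally Lipschitz, $F(S)$ is closed and has Hausdorff dimension at most $2n-4$. So $V'=V_{reg}\setminus F(S)$ is connected and dense in $V$. The map $F^{-1}(V')\to V'$ is a proper holomorphic map of complex manifolds, and its image has interior points. By Remmert's theorem it is onto.The same applies to $(F,h)$ for any $h\in\cA$. Hence $(F,h)(X)\to V$ is a proper morphism of affine varieties, and so it is finite. This shows that $\cA$ lies in the integral closure of $\C[F]$ in a finite field extension. By Noether's finiteness theorem, $\cA$ is a finite $\C[F]$-module. For the last assertion, enlarge $F$ to a set of generators.
\end{proof}

\section{ }

Here we carry out the peak section construction of Tian \cite{tian} and Donaldson--Sun \cite{ds1} on a blow-down $C$, with Lemma \ref{horm} in place of H\"ormander's theorem. Recall that
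$$\cB_k(x)=\sup\{|h(x)|^2e^{-k\psi(x)}:\ h\mbox{ holomorphic on }C,\ \|h\|_{k\psi}\leq1\}.$$

\begin{prop}\label{peak}
We have $\cB_k\leq Ak^n$ on $C$, and $(2\pi/k)^n\cB_k\to1$ locally uniformly on $C^\circ$. Holomorphic functions on $C$ give local coordinates at each point of $C^\circ$, and they separate the points of $C$.
\end{prop}

\begin{proof}
Let $h$ be holomorphic, and work in the metric $kg$. The functions
$$w=|h|e^{-k\psi/2},\qquad w_1=|\partial h-kh\,\partial\psi|\,e^{-k\psi/2}$$
are the norms of a holomorphic section and of its covariant derivative, for a line bundle whose curvature is the K\"ahler form. The Bochner formulas on $C^\circ$ read
$$\Delta w^2=2w_1^2-2nw^2,\qquad\Delta w_1\geq-(n+2)w_1.$$
Both functions are locally bounded on $C$, because $h$ is locally Lipschitz. So these relations hold weakly across $S$. Since $|\nabla w|\leq w_1$, the Caccioppoli inequality and Moser iteration give
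\begin{equation}\label{moser}
\sup_{B_{1/2}(x)}\left(w^2+|\nabla w|^2\right)\leq A\int_{B_1(x)}w^2\qquad\mbox{in }(C,kg),
\end{equation}
with $A=A(n,v)$. In particular $\cB_k\leq Ak^n$.

Near $x\in C^\circ$, take holomorphic coordinates $z$ that are centered and unitary at $x$. Write $\psi=2\,\mathrm{Re}\,q+|z|^2/2+O(|z|^3)$, with $q$ a holomorphic polynomial. The submean value inequality for $he^{-kq}$ on $\{|z|<k^{-2/5}\}$ gives $\cB_k(x)\leq(1+o(1))(k/2\pi)^n$.

Next apply Lemma \ref{horm} to $u=\chi e^{kq}$ and to $u=\chi z_ae^{kq}$, where $\chi$ is a fixed cutoff function with small support that equals $1$ near $x$. The norm $\|\db u\|_{k\psi}$ is exponentially small in $k$. Hence so are $(u-h)e^{-kq}$ and its differential at $x$. The first choice of $u$ gives the matching lower bound for $\cB_k(x)$. Both bounds are locally uniform in $x$. The $n+1$ functions obtained have independent $1$-jets at $x$, so their differentials span the cotangent space.

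Finally, let $x\neq y$ be points of $C$, with $\psi(x)\geq\psi(y)$. Choose $k_j\to\infty$ so that $(C,k_jg,x)$ converges to a tangent cone $T$, with potential $\psi_T$. Given $\varepsilon>0$, choose $\chi\in C_c^\infty(T^\circ)$ with $0\leq\chi\leq1$ and
$$\int_T\big((1-\chi)^2+|\nabla\chi|^2\big)e^{-\psi_T}<\varepsilon.$$
Its support lies in the interior of some $U=[a^{-1},a]\times\Sigma$, where $\Sigma$ is a compact smooth domain in the regular part of the link of $T$.

The Liouville forms $\vartheta=\mathrm{Im}\,\partial\psi$ and $\vartheta_T=\mathrm{Im}\,\partial\psi_T$ are primitives of the K\"ahler forms. So $\gamma_j=k_j\vartheta-\vartheta_T$ satisfies $d\gamma_j\to0$ smoothly on compact subsets of $T^\circ$. On such subsets, $\gamma_j$ is therefore a closed form plus a form that tends to zero. Given $\delta>0$, Dirichlet's approximation theorem provides integers $1\leq m_j\leq m_0(\Sigma,\delta)$ such that $m_j$ times the class of the closed part is within $\delta$ of the lattice $2\pi H^1(\Sigma,\Z)$.

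Pass to a subsequence with $m_j=m$, replace $k_j$ by $mk_j$, and compose the embeddings with the dilation of $T$ by $m^{-1/2}$. The limit is still $T$, and the classes are multiplied by $m$. So there are maps $\beta_j:U\to\R/2\pi\Z$ with
$$\sup_U|k_j\vartheta-\vartheta_T-d\beta_j|\leq A(U)\,\delta+o(1).$$
Define $u_j=\chi\exp\big(\frac12k_j\psi-\frac12\psi_T+\ii\beta_j\big)$. For any function $s$ we have
$$e^{-k\psi/2}\,\db(se^{k\psi/2})=(ds-\ii\,k\vartheta s)^{0,1},$$
and the corresponding expression on $T$, with $k=1$, vanishes for $s=e^{-\psi_T/2}$. Hence, if $\delta$ is small and $j$ is large, $\|\db u_j\|^2_{k_j\psi}\leq2\varepsilon$ in the metric $k_jg$. Lemma \ref{horm} gives holomorphic functions $h_j$ with $\|u_j-h_j\|_{k_j\psi}^2\leq4\varepsilon$ in that metric.

By \eqref{moser}, the functions $|h_j|e^{-k_j\psi/2}$ are bounded and Lipschitz, with constants independent of $j$ and of $\varepsilon\leq1$. Any limit is within $A\sqrt\varepsilon$ of $e^{-\psi_T/2}$ in $L^2(T)$. So for small $\varepsilon$ and large $j$ these functions exceed $1/2$ at $x$. They are at most $A\sqrt\varepsilon<1/2$ at $y$, again by \eqref{moser}, because $u_j$ vanishes on the unit ball about $y$. As $\psi(x)\geq\psi(y)$, we conclude that $|h_j(x)|>|h_j(y)|$.
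\end{proof}

\begin{thebibliography}{99}

\bibitem{and1} M. Anderson, On the topology of complete manifolds of nonnegative Ricci curvature. {\bf Topology 29} (1990).

\bibitem{and2} M. Anderson, Convergence and rigidity of manifolds under Ricci curvature bounds. {\bf Invent. Math. 102} (1990).

\bibitem{akl} M. Anderson, P. Kronheimer, and C. LeBrun, Complete Ricci-flat K\"ahler manifolds of infinite topological type. {\bf Comm. Math. Phys. 125} (1989).

\bibitem{bchm} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, Existence of minimal models for varieties of log general type. {\bf J. Amer. Math. Soc. 23} (2010).

\bibitem{cc} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below, I--III. {\bf J. Differential Geom. 46} (1997) and {\bf 54} (2000).

\bibitem{cn} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture. {\bf Ann. of Math. 182} (2015).

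\bibitem{cm} T. Colding and W. Minicozzi, Large scale behavior of kernels of Schr\"odinger operators. {\bf Amer. J. Math. 119} (1997).

\bibitem{ch} R. Conlon and H.-J. Hein, Classification of asymptotically conical Calabi--Yau manifolds. {\bf Duke Math. J. 173} (2024).

\bibitem{deligne} P. Deligne, Th\'eorie de Hodge II. {\bf Publ. Math. IH\'ES 40} (1971).

\bibitem{demailly} J.-P. Demailly, Complex Analytic and Differential Geometry. Online book, 2012.

\bibitem{ding} Y. Ding, Heat kernels and Green's functions on limit spaces. {\bf Comm. Anal. Geom. 10} (2002).

\bibitem{ds1} S. Donaldson and S. Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry. {\bf Acta Math. 213} (2014).

\bibitem{ds2} S. Donaldson and S. Sun, Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry, II. {\bf J. Differential Geom. 107} (2017).

\bibitem{hz} M. Hallgren and J. Zhang, Singular K\"ahler--Ricci shrinkers and polarized Fano fibrations. Preprint, arXiv:2605.25213.

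\bibitem{hattori} K. Hattori, The volume growth of hyper-K\"ahler manifolds of type $A_\infty$. {\bf J. Geom. Anal. 21} (2011).

\bibitem{huang} X.-T. Huang, On the asymptotic behavior of the dimension of spaces of harmonic functions with polynomial growth. {\bf J. Reine Angew. Math. 762} (2020).

\bibitem{jiang} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited. {\bf J. Funct. Anal. 266} (2014).

\bibitem{joyce} D. Joyce, Quasi-ALE metrics with holonomy $SU(m)$ and $Sp(m)$. {\bf Ann. Global Anal. Geom. 19} (2001).

\bibitem{ls} P. Li and R. Schoen, $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds. {\bf Acta Math. 153} (1984).

\bibitem{yli} Y. Li, A new complete Calabi--Yau metric on $\C^3$. {\bf Invent. Math. 217} (2019).

\bibitem{liu} G. Liu, Compactification of certain K\"ahler manifolds with nonnegative Ricci curvature. {\bf Adv. Math. 382} (2021).

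\bibitem{lm} R. Lockhart and R. McOwen, Elliptic differential operators on noncompact manifolds. {\bf Ann. Scuola Norm. Sup. Pisa 12} (1985).

\bibitem{msy} D. Martelli, J. Sparks, and S.-T. Yau, Sasaki--Einstein manifolds and volume minimisation. {\bf Comm. Math. Phys. 280} (2008).

\bibitem{mok} N. Mok, An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties. {\bf Bull. Soc. Math. France 112} (1984).

\bibitem{nt} A. Neves and G. Tian, Translating solutions to Lagrangian mean curvature flow. {\bf Trans. Amer. Math. Soc. 365} (2013).

\bibitem{sz} S. Sun and J. Zhang, No semistability at infinity for Calabi--Yau metrics asymptotic to cones. {\bf Invent. Math. 233} (2023).

\bibitem{tian} G. Tian, On a set of polarized K\"ahler metrics on algebraic manifolds. {\bf J. Differential Geom. 32} (1990).

\bibitem{wang} J. Wang, On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces. {\bf Ann. Fac. Sci. Toulouse Math. 30} (2021).

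\bibitem{yau} S.-T. Yau, The role of partial differential equations in differential geometry. {\bf Proceedings of the International Congress of Mathematicians}, Helsinki, 1978.

\end{thebibliography}

\end{document}
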